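\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm,enumerate}
\renewcommand{\baselinestretch}{1.1}

\newcommand{\comps}{{\mathbb C}}
\newcommand{\ints}{{\mathbb Z}}
\newcommand{\posints}{{\mathbb N}}
\newcommand{\Tensor}{\mathbin{\hat{\otimes}}}
\newcommand{\A}{{\mathfrak A}}
\newcommand{\dd}{{\mathbf d}}
\newcommand{\id}{{\mathrm{id}}}
\newcommand{\AM}{\operatorname{AM}}
\newcommand{\AD}{\operatorname{AD}}
\newcommand{\VN}{\operatorname{VN}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
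\newtheorem*{example}{Example}
\newtheorem*{rems}{Remarks}
\newenvironment{remarks}{\begin{rems}\begin{enumerate}}{\end{enumerate}\end{rems}}
\newenvironment{items}{\begin{enumerate}[\rm (i)]}{\end{enumerate}}

\title{Amenability and amenability constants \\ of Fig\`a-Talamanca--Herz algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a locally compact group, let $p\in(1,\infty)$, and set $s=2/\max\{p,p'\}$. We show that the Fig\`a-Talamanca--Herz algebra $A_p(G)$ is amenable if and only if $G$ has an abelian subgroup of finite index, as conjectured by V.~Runde. If $G$ is not abelian, then the amenability constant of $A_p(G)$ is at least $\frac12(1+2^s)$, with equality precisely if the center of $G$ has index four. Both results rest on a lower bound for the amenability constant: the $s$-th moment of the degrees in the regular representation of $G$, viewed as a discrete group. For $p=2$, this bound is always exact, which proves a conjecture of Y.~Choi and M.~Ghandehari. For $p\neq2$ and finite $G$, it is exact if and only if $G$ is monomial.
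\end{abstract}

\section*{Introduction}

Let $G$ be a locally compact group, let $G_d$ be the underlying discrete group, and let $A(G)$ and $B(G)$ be the Fourier and Fourier--Stieltjes algebras of P.~Eymard (\cite{Eym}). We call $G$ \emph{almost abelian} if it has an abelian subgroup of finite index. The amenability of $A(G)$ and its amenability constant $\AM(A(G))$ have been studied for three decades:
\begin{itemize}
\item \textit{Finite groups.} B.~E.~Johnson (\cite{Joh2}) showed that $\AM(A(G))=|G|^{-1}\sum_{\pi\in\hat G}d_\pi^3$ for finite $G$, where $d_\pi$ is the degree of $\pi$.
\item \textit{Amenability.} B.~E.~Forrest and V.~Runde (\cite{FR}) proved that $A(G)$ is amenable exactly when $G$ is almost abelian. Runde (\cite{Run1}) noted that $\AM(A(G))\geq\AD(G)$, where $\AD(G)\in[1,\infty]$ is the norm in $B(G_d\times G_d)$ of the indicator function of the anti-diagonal $\{(x,x^{-1}):x\in G\}$.
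\item \textit{Sharp constants.} Y.~Choi (\cite{Cho}) expressed $\AD(G)$ through the Plancherel measure for countable, almost abelian $G$. He deduced that $\AM(A(G))\geq\frac32$ for all non-abelian $G$, and asked if $\AM(A(G))=\AD(G)$ always holds. Choi and M.~Ghandehari (\cite{CG}) stated this as a conjecture and verified it for several classes of groups, among them the countable groups with only two degrees of irreducible representations.
\end{itemize}

Much less has been known about the algebras $A_p(G)$ of C.~Herz (\cite{Her1} and \cite{Her2}), of which $A(G)$ is the case $p=2$. In \cite[Theorem 2.9]{Run2}, Runde showed that $A_p(G)$ is $1$-amenable if and only if $G$ is abelian. At the end of that paper, he conjectured that $A_p(G)$ can be amenable only if $G$ is almost abelian. For $p=2$, this follows by applying the Cohen--Host idempotent theorem (\cite{Hos}) to the anti-diagonal, but the Banach space version of that theorem used in \cite{Run2} covers only idempotents of norm one.

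In this paper, we prove Runde's conjecture. Let $p'$ be the exponent dual to $p$, and set
\[
  s(p):=\frac{2}{\max\{p,p'\}}\in(0,1].
\]
In Section 1, we introduce numbers $J_s(G)\in[1,\infty]$ which equal $|G|^{-1}\sum_\pi d_\pi^{2+s}$ for finite $G$, and which are finite precisely for almost abelian $G$. Our basic result (Theorem \ref{lower}) is that
\begin{equation}\label{basic}
  \AM(A_p(G))\geq J_{s(p)}(G)
\end{equation}
for every $G$ and every $p\in(1,\infty)$. No idempotent theorem is used. Instead, we deform an approximate diagonal holomorphically in the exponent, average over $G$, and apply the three lines theorem. The conjecture follows in a quantitative form (Theorem \ref{main}): no irreducible unitary representation of $G$ has degree larger than $\AM(A_p(G))^{\max\{p,p'\}}$.

We then examine how sharp (\ref{basic}) is. First, equality holds for all $G$ if $p=2$, which settles the conjecture of Choi and Ghandehari, and for all $p$ if $G$ is almost abelian and monomial (Theorem \ref{exact}). As a consequence, the hypothesis of $1$-amenability in Runde's theorem can be relaxed to $C$-amenability with $C<\frac12(1+2^{s(p)})$, and this threshold is optimal for each $p$ (Theorem \ref{gap}). Secondly, if $p\neq2$, then (\ref{basic}) is strict for every finite group that is not monomial (Theorem \ref{finite}).

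In a short last section, we show that the Cohen--Host theorem fails for isometric representations on $L^p$-spaces whenever $p\neq2$. This answers another question raised in \cite{Run2}.

\section{Degrees in the regular representation of a discrete group}

In this section, $G$ is a discrete group and $s\in(0,1]$. Representations are unitary, and $\deg(G)$ is the supremum of the degrees of the irreducible ones. For a finite-dimensional representation $\rho$, we set $\theta_\rho:=d_\rho^{-1}\Tr\rho(\cdot)$.

We have $B(G)=C^*(G)^*$ (\cite{Eym}). Membership in a closed ball of $B(G)$ can be tested against finitely supported functions, so that these balls are stable under pointwise limits and pointwise averages. The dual of $B(G)$ is the von Neumann algebra $W^*(G):=C^*(G)^{**}$. For $n\in\posints$, let $q_n\in W^*(G)$ be the central projection belonging to the summand of type $\mathrm I_n$, and set $q_\infty:=1-\sum_{n\in\posints}q_n$.

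We require the following facts:
\begin{itemize}
\item For $n\in\posints$, the projection $q_n$ is the sum of the diagonal of a system of $n\times n$ matrix units. Since $W^*(G)q_\infty$ has no finite summand of type I, the same holds for $q_\infty$ with matrix units of any prescribed finite size (\cite[Lemmas 6.3.3 and 6.5.6]{KR}).
\item Let $I_n\subset C^*(G)$ be the common kernel of the representations of degree at most $n$. Then the $w^*$-closure of $I_n$ is $W^*(G)(1-q_1-\cdots-q_n)$. Indeed, $C^*(G)/I_n$ satisfies the standard polynomial identity of $M_n$, and so does its bidual; conversely, $W^*(G)q_m$ has a faithful family of $m$-dimensional representations.
\item If $G$ has an abelian normal subgroup of finite index $k$, then $\deg(G)\leq k$. If the group von Neumann algebra $\VN(G)$ is of type I, then $G$ is almost abelian (\cite{Kan} and \cite{Smi}).
\end{itemize}

\begin{definition}
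For $n\in\posints\cup\{\infty\}$, let $\nu_n:=\langle\delta_e,q_n\rangle$, and define
\[
  J_s(G):=\sum_{n\in\posints\cup\{\infty\}}n^s\nu_n,
\]
where $\infty\cdot0=0$. For a locally compact group $G$, we set $J_s(G):=J_s(G_d)$.
\end{definition}

Thus $(\nu_n)$ is a probability distribution, and for $n\in\posints$, the number $\nu_n$ is the mass that the canonical trace $\tau$ gives to the type $\mathrm I_n$ summand of $\VN(G)$.

\begin{example}
If $G$ is finite, then $J_s(G)=|G|^{-1}\sum_{\pi\in\hat G}d_\pi^{2+s}$. If $G$ is countable and almost abelian, then $J_1(G)$ is Choi's expression for $\AD(G)$ (\cite[Theorem 1.5]{Cho}).
\end{example}

For $\phi\colon G\to\comps$, define $\phi^\sharp\colon G\times G\to\comps$ by $\phi^\sharp(x,y):=\phi(xy)$. Our first lemma is a von Neumann algebraic form of the computation with the flip operator that underlies the formulas in \cite{Joh2} and \cite{Cho}.

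\begin{lemma}\label{flip}
Let $\phi\in B(G)$ be such that $\phi^\sharp\in B(G\times G)$. Then
\[
  \sum_{n=1}^r n\,|\langle\phi,q_n\rangle|+r\,|\langle\phi,q_\infty\rangle|\leq\|\phi^\sharp\|_{B(G\times G)}\qquad(r\in\posints).
\]
\end{lemma}

\begin{proof}
There are commuting representations $\pi_1$ and $\pi_2$ of $G$ and vectors $\xi,\eta$ with $\|\xi\|\|\eta\|=\|\phi^\sharp\|$ such that $\phi(xy)=(\pi_1(x)\pi_2(y)\xi\,|\,\eta)$. The normal extensions of $\pi_1$ and $\pi_2$ to $W^*(G)$ still commute, and separate $w^*$-continuity gives
\[
  \langle\phi,ab\rangle=(\pi_1(a)\pi_2(b)\xi\,|\,\eta)\qquad(a,b\in W^*(G)).
\]
Let $(e_{jl})$ be $n\times n$ matrix units with $\sum_je_{jj}=q$, and set $U:=\sum_{j,l}\pi_1(e_{jl})\pi_2(e_{lj})$. Then
\[
  U=U^*,\qquad U^2=\pi_1(q)\pi_2(q),\qquad\text{and}\qquad(U\xi\,|\,\eta)=n\langle\phi,q\rangle.
\]
Apply this to $q_1,\ldots,q_r$, and to $q_\infty$ with matrix units of size $r$. We obtain self-adjoint partial isometries with mutually orthogonal supports. Every linear combination of them with unimodular coefficients is a contraction, and a suitable choice of the coefficients yields the claim.
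\end{proof}

\begin{proposition}\label{Jprop}
\begin{items}
\item $J_s(G)<\infty$ if and only if $G$ is almost abelian. In this case, $\deg(G)^{s/2}\leq J_s(G)\leq\deg(G)^s$.
\item If $G$ is not abelian, then $J_s(G)\geq\frac12(1+2^s)$, with equality if and only if the center $Z(G)$ has index four.
\end{items}
\end{proposition}

\begin{proof}
We write $q_n$ also for the image of $q_n$ in $\VN(G)$, so that $\nu_n=\tau(q_n)$, and we denote the left regular representation by $\lambda$.

(i): If $J_s(G)<\infty$, then $\nu_\infty=0$. As $\tau$ is faithful, $\VN(G)$ is then of type I, so that $G$ is almost abelian. Conversely, let $G$ be almost abelian. Then $\deg(G)<\infty$, and $\nu_n=0$ for $\deg(G)<n\leq\infty$. This gives the upper estimate.

For the lower estimate, let $\sigma$ be an irreducible representation of degree $d$. By Fell's absorption principle, $\lambda(x)\mapsto\lambda(x)\otimes\sigma(x)$ extends to a normal $^*$-homomorphism $\kappa\colon\VN(G)\to\VN(G)\otimes M_d$. It satisfies $(\tau\otimes\mathrm{tr})\circ\kappa=\tau$, where $\mathrm{tr}$ is the normalized trace. Since $q_n\otimes1$ is central, $P_{mn}:=\kappa(q_m)(q_n\otimes1)$ is a projection. The numbers $\nu_{mn}:=(\tau\otimes\mathrm{tr})(P_{mn})$ form a probability distribution on $\posints^2$, and both of its marginals are $(\nu_n)$.

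Suppose that $P_{mn}\neq0$. Choose an irreducible representation $\rho$ of the $C^*$-algebra $\VN(G)$ with $(\rho\otimes\id)(P_{mn})\neq0$. Then $\rho(q_n)=1$, so that $\rho$ has degree $n$. The representation $(\rho\otimes\id)\circ\kappa$ does not annihilate $q_m$, and hence has a subrepresentation $\rho'$ of degree $m$. Restricting to $G$, we have $\rho'\subset\rho\otimes\sigma$. It follows that $\sigma\subset\bar\rho\otimes\rho'$, whence $d\leq mn$. Consequently,
\[
  J_s(G)=\sum_{m,n}\frac{m^s+n^s}{2}\,\nu_{mn}\geq\sum_{m,n}(mn)^{s/2}\nu_{mn}\geq d^{s/2}.
\]

(ii): In $\VN(G)$, the projection $q_1$ has as its range the vectors in $\ell^2(G)$ that are fixed by the commutator subgroup $G'$. Hence, $\nu_1=1/|G'|\leq\frac12$. The inequality follows, and equality holds if and only if $\nu_1=\nu_2=\frac12$.

If $[G:Z(G)]=4$, then $|G'|=2$, and $G$ has an abelian subgroup of index two. Thus $\nu_1=\nu_2=\frac12$.

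Conversely, let $\nu_1=\nu_2=\frac12$. Then $G'=\{e,c\}$ with $c$ central, $G/Z(G)$ is a vector space over $\mathbb F_2$, and the commutator induces a non-degenerate alternating form on it. Since $0\neq q_2\leq\frac12(1-\lambda(c))$, there is a representation $\rho$ of degree two with $\rho(c)=-1$. If $G/Z(G)$ had dimension greater than two, it would contain two mutually orthogonal hyperbolic pairs. These would give two pairs of anticommuting unitaries in $M_2$, each pair commuting with the other. This is impossible because one such pair already generates $M_2$.
\end{proof}

\begin{remark}
For $s=1$, part (ii) corresponds to \cite[Theorems 1.6 and 1.7]{Cho}.
\end{remark}

To construct approximate diagonals, we have to write $J_s(G)$ as the integral of a sufficiently regular function.

\begin{lemma}\label{omega}
Let $N$ be an abelian normal subgroup of finite index $k$ in $G$, and let $X$ be its compact dual group with Haar probability measure $\mu$. For $\gamma\in X$, decompose $\pi_\gamma:=\Ind_N^G\gamma$ as a direct sum of irreducible representations $\rho_j$, and set
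\[
  \omega_s(\gamma):=\frac1k\sum_jd_{\rho_j}^{1+s}.
\]
Then $\omega_s$ is a bounded Borel function, it is continuous at $\mu$-almost every point, and $\int_X\omega_s\,d\mu=J_s(G)$.
\end{lemma}

\begin{proof}
We have $\omega_s(\gamma)=\sum_{n\leq k}n^s\langle\theta_{\pi_\gamma},q_n\rangle$. Let $a\in C^*(G)$. By the formula for an induced character, $\gamma\mapsto\langle\theta_{\pi_\gamma},a\rangle$ is continuous, and
\begin{equation}\label{bary}
  \int_X\langle\theta_{\pi_\gamma},a\rangle\,d\mu(\gamma)=\langle\delta_e,a\rangle.
\end{equation}
Let $a$ run through an increasing approximate identity of $I_n$. Monotone convergence for nets of continuous functions shows that (\ref{bary}) also holds for $a=1-q_1-\cdots-q_n$, with a lower semicontinuous integrand. Taking differences, we see that $\omega_s$ is Borel and has integral $J_s(G)$.

For $x\in G$, the set $[x,N]:=\{xyx^{-1}y^{-1}:y\in N\}$ is a subgroup of $N$ that depends only on $xN$. It is finite if and only if the centralizer of $x$ in $N$ has finite index in $N$. Hence, $K:=\{x\in G:[x,N]\text{ is finite}\}$ is a subgroup containing $N$, and its center has finite index. By Schur's theorem, $K'$ is finite.

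The characters fixed by $x$ form the closed subgroup $[x,N]^\perp$ of $X$, which is $\mu$-null if $x\notin K$. Removing these finitely many null subgroups from $X$, we obtain an open set $V$ of full measure such that the stabilizer of each $\gamma\in V$ lies in $K$.

Let $\gamma\in V$, and let $\rho$ be an irreducible summand of $\Ind_N^K\gamma$. The blocks of $\Ind_K^G\rho$ that belong to distinct cosets of $K$ have no character of $N$ in common. An operator commuting with $\Ind_K^G\rho$ therefore preserves the block $\rho$, is scalar there, and so is scalar. Thus $\Ind_K^G\rho$ is irreducible, and $\omega_s(\gamma)$ is determined by the degrees of the irreducible summands of $\Ind_N^K\gamma$.

If $\gamma_1\in V$ agrees with $\gamma$ on the finite group $N\cap K'$, then $\gamma_1\bar\gamma$ extends to a character $\beta$ of $K$, and $\Ind_N^K\gamma_1\cong\beta\otimes\Ind_N^K\gamma$. Hence, $\omega_s(\gamma_1)=\omega_s(\gamma)$, so that $\omega_s$ is locally constant on $V$.
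\end{proof}

\section{Applications to $A_p(G)$}

Now let $G$ be a locally compact group with a left Haar measure, and let $p\in(1,\infty)$. We use the conventions of \cite{Run2}. With $\check\eta(x):=\eta(x^{-1})$, we have
\[
  (\xi\ast\check\eta)(x)=\int_G\xi(xw)\eta(w)\,dw\qquad(\xi\in L^p(G),\ \eta\in L^{p'}(G),\ x\in G),
\]
and $A_p(G)$ is the image of the projective tensor product $L^p(G)\Tensor L^{p'}(G)$ under $\xi\otimes\eta\mapsto\xi\ast\check\eta$, with the quotient norm. We shall use these facts:
\begin{itemize}
\item $A_p(G)$ is a Banach algebra of continuous functions with character space $G$ (\cite{Her1} and \cite[Theorem 3]{Her2}).
\item $A_p(G)$ has a bounded approximate identity if and only if $G$ is amenable, and the bound can then be taken to be $1$ (\cite[Theorem 6]{Her2}).
\item If $G$ is amenable, then $A(G)\subset A_p(G)$ contractively (\cite[Theorem C]{Her1}), and $A(G)$ is dense in $A_p(G)$.
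\item The map $f\mapsto\check f$ is an isometric algebra isomorphism from $A_p(G)$ onto $A_{p'}(G)$. In the proofs of the theorems of this section, we may and do therefore suppose that $p\geq2$, so that $s:=s(p)=2/p$.
\end{itemize}

\begin{definition}[see \cite{Joh1}]
Let $\A$ be a Banach algebra with multiplication map $\Delta\colon\A\Tensor\A\to\A$. A bounded net $(\dd_\alpha)_\alpha$ in $\A\Tensor\A$ is an \emph{approximate diagonal} if
\[
  a\cdot\dd_\alpha-\dd_\alpha\cdot a\to0\qquad\text{and}\qquad a\,\Delta\dd_\alpha\to a\qquad(a\in\A).
\]
If there is one bounded by $C$, then $\A$ is \emph{$C$-amenable}. The infimum of all such $C$ is the \emph{amenability constant} $\AM(\A)$, and $\A$ is \emph{amenable} if $\AM(\A)<\infty$.
\end{definition}

\subsection{Amenability}

\begin{theorem}\label{lower}
Let $G$ be a locally compact group, and let $p\in(1,\infty)$. Then
\[
  \AM(A_p(G))\geq J_{s(p)}(G).
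\]
\end{theorem}

We use the deformation from Thorin's proof of the Riesz--Thorin theorem. Call $f\in A_p(G)$ \emph{elementary} if it is given as $f=\xi\ast\check\eta$ with simple functions $\xi$ and $\eta$ such that $\|\xi\|_p=\|\eta\|_{p'}=1$. The closed unit ball of $A_p(G)\Tensor A_p(G)$ is the closed convex hull of the tensors $f\otimes g$ with $f$ and $g$ elementary. For elementary $f$ and $z\in\comps$, set
\[
  \xi_z:=\sgn(\xi)\,|\xi|^{pz/2},\qquad\eta_z:=\sgn(\eta)\,|\eta|^{p'(1-z/2)},\qquad f_z:=\xi_z\ast\check\eta_z,
\]
where $\xi_z$ and $\eta_z$ vanish wherever $\xi$ and $\eta$, respectively, do. Then $f_{2/p}=f$, and $f_z$ is a finite sum of terms $e^{cz}u$ with $c\in\mathbb R$ and $u\in A(G)$. H\"older's inequality gives
\begin{equation}\label{thorin}
  \|f_z\|_\infty\leq1\quad(0\leq\re z\leq2)\qquad\text{and}\qquad\|f_z\|_{A(G)}\leq1\quad(\re z=1).
\end{equation}

The main step towards Theorem \ref{lower} is:

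\begin{proposition}\label{family}
Suppose that $A_p(G)$ is $C$-amenable, and let $\Omega:=\{z\in\comps:0<\re z<2\}$. Then there is a holomorphic map $\Omega\to B(G_d)$, $z\mapsto\phi_z$, such that:
\begin{items}
\item $\phi_{2/p}=\delta_e$;
\item $\|\phi_z\|_{B(G_d)}\leq C$ for all $z\in\Omega$;
\item $\phi_z^\sharp\in B(G_d\times G_d)$ with $\|\phi_z^\sharp\|\leq C$ whenever $\re z=1$.
\end{items}
\end{proposition}

\begin{proof}
Let $(\dd_\alpha)_\alpha$ be an approximate diagonal bounded by $C$. For $a\in A_p(G)$ and $x,y\in G$, we have
\begin{align*}
  |a(xy)-a(y)|\,|\dd_\alpha(xy,y)|&\leq\|a\cdot\dd_\alpha-\dd_\alpha\cdot a\|,\\
  |a(y)|\,|\dd_\alpha(y,y)-1|&\leq\|a\,\Delta\dd_\alpha-a\|.
\end{align*}
Since $A_p(G)$ separates the points of $G$ and vanishes at none of them, it follows for each $x\in G$ that $\dd_\alpha(xy,y)\to\delta_e(x)$ uniformly for $y$ in compact sets.

As $A_p(G)$ has a bounded approximate identity, $G$ is amenable. Let $\mathbb I$ be the directed set of all pairs $i=(F,\epsilon)$ with $F\subset G$ finite and $\epsilon>0$. For each such $i$, Reiter's condition (see \cite{Pie}) provides a compactly supported probability density $m_i$ on $G$ with
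\[
  \|m_i(x\,\cdot)-m_i\|_1<\epsilon\qquad(x\in F).
\]
Having fixed $m_i$, we approximate a suitable $\dd_\alpha$ in norm by a finite sum $\dd^i=\sum_jc_jf^j\otimes g^j$, where $c_j>0$, $\sum_jc_j\leq C$, and all $f^j$ and $g^j$ are elementary, in such a way that
\begin{equation}\label{near}
  |\dd^i(xy,y)-\delta_e(x)|<\epsilon\qquad(x\in F,\ y\in\supp m_i).
\end{equation}
For $z\in\Omega$, set $\dd^i_z:=\sum_jc_jf^j_z\otimes g^j_z$ and
\[
  \phi^i_z(x):=\int_G\dd^i_z(xy,y)\,m_i(y)\,dy\qquad(x\in G).
\]
By (\ref{thorin}), we have $|\dd^i_z|\leq C$ on $G\times G$. Thus $z\mapsto\phi^i_z(x)$ is holomorphic and bounded by $C$. Let $\mathfrak U$ be an ultrafilter on $\mathbb I$ containing the order filter, and define $\phi_z(x):=\lim_{\mathfrak U}\phi^i_z(x)$. By Montel's theorem, $z\mapsto\phi_z(x)$ is holomorphic on $\Omega$ for each $x\in G$. From (\ref{near}), we obtain (i).

To prove (ii), fix $z\in\Omega$, and consider
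\[
  \psi^i:=\sum_jc_j\,\big(f^j_z\sqrt{m_i}\big)\ast\big(g^j_z\sqrt{m_i}\big)^\vee.
\]
The first estimate in (\ref{thorin}) gives $\|\psi^i\|_{A(G)}\leq C$. Moreover,
\[
  |\psi^i(x)-\phi^i_z(x)|\leq C\int_G\Big|\sqrt{m_i(xy)}-\sqrt{m_i(y)}\Big|\sqrt{m_i(y)}\,dy\leq C\,\|m_i(x\,\cdot)-m_i\|_1^{1/2}\to0.
\]
Hence, $\phi_z$ is a pointwise limit of functions of norm at most $C$ in $B(G_d)$.

To prove (iii), let $\re z=1$ and $x_1,x_2\in G$. Substituting $x_2^{-1}y$ for $y$, we get
\[
  \phi^i_z(x_1x_2)=\int_G\dd^i_z(x_1y,x_2^{-1}y)\,m_i(x_2^{-1}y)\,dy,
\]
and therefore
\[
  \phi_z^\sharp(x_1,x_2)=\lim_{\mathfrak U}\sum_jc_j\int_Gf^j_z(x_1y)\,g^j_z(x_2^{-1}y)\,m_i(y)\,dy.
\]
Translations and the map $f\mapsto\check f$ are isometries of $B(G_d)$. By the second estimate in (\ref{thorin}), the function $(x_1,x_2)\mapsto f^j_z(x_1y)g^j_z(x_2^{-1}y)$ thus lies in the unit ball of $B(G_d\times G_d)$ for each $y$. Averaging and passing to the limit, we obtain (iii).

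Finally, $z\mapsto\langle\phi_z,a\rangle$ is holomorphic for finitely supported $a$, and hence, by (ii), for all $a\in C^*(G_d)$. A bounded, $w^*$-holomorphic map into a dual Banach space is holomorphic in norm.
\end{proof}

\begin{proof}[Proof of Theorem \emph{\ref{lower}}]
Suppose that $A_p(G)$ is $C$-amenable, and let $(\phi_z)_{z\in\Omega}$ be as in Proposition \ref{family}. Fix $r\in\posints$. With the projections $q_n\in W^*(G_d)$, define
\[
  \Phi(z):=\Big\langle\phi_z,\ \sum_{n=1}^rn^zq_n+r^zq_\infty\Big\rangle\qquad(z\in\Omega).
\]
Then $\Phi$ is holomorphic, and $|\Phi(z)|\leq Cr^{\re z}$ by Proposition \ref{family}(ii). On the line $\re z=1$, Proposition \ref{family}(iii) and Lemma \ref{flip} give the better estimate $|\Phi(z)|\leq C$.

Let $0<\epsilon<s$. The three lines theorem for the strip $\epsilon\leq\re z\leq1$ yields $|\Phi(s)|\leq Cr^\epsilon$. Letting $\epsilon\to0$ and recalling that $\phi_s=\delta_e$, we arrive at
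\[
  \sum_{n=1}^rn^s\nu_n+r^s\nu_\infty\leq C.
\]
Since $r$ is arbitrary, this means that $J_s(G)\leq C$.
\end{proof}

We can now prove Runde's conjecture:

\begin{theorem}\label{main}
For a locally compact group $G$, the following are equivalent:
\begin{items}
\item $G$ is almost abelian;
\item $A_p(G)$ is amenable for all $p\in(1,\infty)$;
\item $A_p(G)$ is amenable for at least one $p\in(1,\infty)$.
\end{items}
In this case, every irreducible unitary representation $\pi$ of $G$ satisfies
\[
  d_\pi\leq\AM(A_p(G))^{\max\{p,p'\}}\qquad(p\in(1,\infty)).
\]
\end{theorem}

\begin{proof}
(i) $\Longrightarrow$ (ii) is known: $A(G)$ is amenable (\cite[Theorem 2.3]{FR}), and it embeds contractively and densely into $A_p(G)$. The implication (ii) $\Longrightarrow$ (iii) is trivial. Both (iii) $\Longrightarrow$ (i) and the estimate follow from Theorem \ref{lower} and Proposition \ref{Jprop}(i).
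\end{proof}

\subsection{Amenability constants}

We call an almost abelian, locally compact group \emph{monomial} if each of its continuous irreducible unitary representations is induced from a continuous character of an open subgroup. Here, and below, characters are one-dimensional.

\begin{theorem}\label{exact}
Let $G$ be a locally compact group.
\begin{items}
\item We have $\AM(A(G))=J_1(G)=\AD(G)$.
\item If $G$ is almost abelian and monomial, then $\AM(A_p(G))=J_{s(p)}(G)$ for all $p\in(1,\infty)$.
\end{items}
\end{theorem}

Let $\rho$ be a continuous unitary representation of $G$ of finite degree with matrix entries $\rho_{jl}$, and let $u\in A(G)$. We define
\[
  \mathbf t(\rho,u):=\frac1{d_\rho}\sum_{j,l}\rho_{jl}u\otimes\overline{\rho_{jl}}\,u\in A(G)\otimes A(G).
\]
As a function on $G\times G$, this is $\theta_\rho(xy^{-1})u(x)u(y)$; being of finite rank, the tensor is determined by that function. If $\gamma$ is a character of a subgroup of $G$, we write $\dot\gamma$ for its extension by zero.

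\begin{lemma}\label{tensor}
Let $G$ be amenable, let $p\geq2$, and let $\|u\|_{A(G)}\leq1$. Suppose that $p=2$ or that $\rho$ is induced from a continuous character of an open subgroup. Then
\[
  \|\mathbf t(\rho,u)\|_{A_p(G)\Tensor A_p(G)}\leq d_\rho^{2/p}.
\]
\end{lemma}

\begin{proof}
Set $d:=d_\rho$. If $p=2$, the claim holds because each of the $d^2$ summands has norm at most one.

If $\rho$ is induced from a character, then $\theta_\rho$ is an average of functions $\dot\gamma$, where $\gamma$ is a continuous character of an open subgroup $H$ of index $d$. Since $\theta_\rho(xy^{-1})=\theta_\rho(y^{-1}x)$, it is enough to estimate $\dot\gamma(y^{-1}x)u(x)u(y)$. Let $t_1,\ldots,t_d$ represent the left cosets of $H$. For $\varepsilon\in\{\pm1\}^d$, define $f_\varepsilon(t_lh):=\varepsilon_l\gamma(h)$ for $h\in H$. Then
\[
  \dot\gamma(y^{-1}x)=2^{-d}\sum_\varepsilon f_\varepsilon(x)\overline{f_\varepsilon(y)}\qquad(x,y\in G).
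\]
As $\overline{f_\varepsilon}$ is of the same form as $f_\varepsilon$, it remains to show that $f:=f_\varepsilon$ multiplies $A_p(G)$ with norm at most $d^{1/p}$.

This is an instance of Herz's argument in \cite{Her1}. Since $f(xh)=f(x)\gamma(h)$ for $h\in H$, we have $f(x)=\sum_lf(xwt_l)\dot\gamma(t_l^{-1}w^{-1})$ for all $x,w\in G$. Hence,
\[
  f\,(\xi\ast\check\eta)=\sum_{l=1}^d\xi_l\ast\check\eta_l,\qquad\text{where}\quad\xi_l(y):=f(yt_l)\xi(y),\quad\eta_l(w):=\dot\gamma(t_l^{-1}w^{-1})\eta(w).
\]
We have $\|\xi_l\|_p=\|\xi\|_p$ and $\sum_l\|\eta_l\|_{p'}^{p'}=\|\eta\|_{p'}^{p'}$. By H\"older's inequality, it follows that $\sum_l\|\xi_l\|_p\|\eta_l\|_{p'}\leq d^{1/p}\|\xi\|_p\|\eta\|_{p'}$.
\end{proof}

The approximate diagonals below have the familiar shape $\psi(xy^{-1})u(x)u(y)$; what matters is the estimate of their norms.

\begin{proof}[Proof of Theorem \emph{\ref{exact}}]
Lemma \ref{flip}, applied to $\delta_e$, gives $J_1(G)\leq\AD(G)$, and $\AD(G)\leq\AM(A(G))$ by \cite[Lemma 3.1]{Run1}. In view of Theorem \ref{lower} and Proposition \ref{Jprop}(i), it is therefore enough to show that $\AM(A_p(G))\leq J_s(G)$ if $G$ is almost abelian and either $p=2$ or $G$ is monomial.

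Passing to the closure of an abelian subgroup of finite index, and then to its normal core, we find an open, abelian, normal subgroup $N$ of finite index. Choose a net $(h_\alpha)_\alpha$ of compactly supported probability densities on $\hat N$ such that $\|h_\alpha(\beta\,\cdot)-h_\alpha\|_1\to0$ uniformly for $\beta$ in compact subsets of $\hat N$. After averaging over $G/N$, we can suppose that each $h_\alpha$ is $G$-invariant. With $\pi_\gamma:=\Ind_N^G\gamma$, set
\[
  \psi_\alpha(x):=\int_{\hat N}\theta_{\pi_\gamma}(x)h_\alpha(\gamma)\,d\gamma=\int_{\hat N}\dot\gamma(x)h_\alpha(\gamma)\,d\gamma\qquad(x\in G).
\]
Then $\psi_\alpha$ vanishes outside $N$, we have $\psi_\alpha(e)=1$, and
\begin{equation}\label{reiter}
  \|(\beta-1)\psi_\alpha\|_{A(N)}\to0\qquad\text{uniformly for $\beta$ in compact subsets of $\hat N$}.
\end{equation}
In particular, $\psi_\alpha\to\delta_e$ pointwise.

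Let $\|u\|_{A(G)}\leq1$. The matrix entries of $\pi_\gamma$ are two-sided translates of $\dot\gamma$, and multiplication by $\gamma$ in $A(N)$ is translation in $L^1(\hat N)$. Hence, $\gamma\mapsto\mathbf t(\pi_\gamma,u)$ is continuous from $\hat N$ into $A(G)\Tensor A(G)$, and we can form the Bochner integral
\[
  \dd_{\alpha,u}:=\int_{\hat N}\mathbf t(\pi_\gamma,u)\,h_\alpha(\gamma)\,d\gamma.
\]
It satisfies $\dd_{\alpha,u}(x,y)=\psi_\alpha(xy^{-1})u(x)u(y)$ and $\Delta\dd_{\alpha,u}=u^2$.

We first estimate its norm. Apply Lemma \ref{tensor} to the irreducible summands of $\pi_\gamma$. With $\omega_s$ as in Lemma \ref{omega} for the group $G_d$, this gives
\[
  \|\dd_{\alpha,u}\|_{A_p(G)\Tensor A_p(G)}\leq\int_{\hat N}\omega_s(\gamma)h_\alpha(\gamma)\,d\gamma.
\]
Since $\psi_\alpha\to\delta_e$ pointwise, the measures $h_\alpha(\gamma)\,d\gamma$, viewed as measures on the compact group $X=\widehat{N_d}$, converge to $\mu$ in the $w^*$-topology. The bounded Borel function $\omega_s$ is continuous $\mu$-almost everywhere, so that
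\begin{equation}\label{limit}
  \int_{\hat N}\omega_s(\gamma)h_\alpha(\gamma)\,d\gamma\to\int_X\omega_s\,d\mu=J_s(G).
\end{equation}

Next, we claim that $a\cdot\dd_{\alpha,u}-\dd_{\alpha,u}\cdot a\to0$ in $A(G)\Tensor A(G)$ for fixed $a\in A(G)$ and fixed $u$. Decomposing along the cosets of $N$, we can identify $A(G)\Tensor A(G)$, up to an equivalent norm, with a finite direct sum of copies of $A(N)\Tensor A(N)=A(N\times N)$. Only the blocks $Nt\times Nt$ contribute. Fix $t\in G$, and write $a(xt)=\int_{\hat N}b(\beta)\beta(x)\,d\beta$ for $x\in N$, with $b\in L^1(\hat N)$. For $x,y\in N$, we have
\[
  \big(a(xt)-a(yt)\big)\psi_\alpha(xy^{-1})=\int_{\hat N}b(\beta)\,\beta(y)\,\big((\beta-1)\psi_\alpha\big)(xy^{-1})\,d\beta.
\]
The norm of this function in $B(N\times N)$ is at most $\int_{\hat N}|b(\beta)|\,\|(\beta-1)\psi_\alpha\|_{A(N)}\,d\beta$, which tends to zero by (\ref{reiter}). Multiplication by the function $u(xt)u(yt)$, which lies in $A(N\times N)$, proves the claim.

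Finally, let $C>J_s(G)$, let $F\subset A(G)$ be finite, and let $\epsilon>0$. Choose $u$ in the unit ball of $A(G)$ with $\|au^2-a\|<\epsilon$ for $a\in F$. By the claim and (\ref{limit}), there is $\alpha$ such that $\|a\cdot\dd_{\alpha,u}-\dd_{\alpha,u}\cdot a\|<\epsilon$ for $a\in F$ and such that $\dd_{\alpha,u}$ has norm at most $C$ in $A_p(G)\Tensor A_p(G)$. Since $A(G)$ embeds contractively and densely into $A_p(G)$, it follows that $A_p(G)$ is $C$-amenable.
\end{proof}

This yields the optimal form of \cite[Theorem 2.9]{Run2}:

\begin{theorem}\label{gap}
For a locally compact group $G$ and $p\in(1,\infty)$, the following are equivalent:
\begin{items}
\item $G$ is abelian;
\item $A_p(G)$ is $C$-amenable for some $C<\frac12(1+2^{s(p)})$.
\end{items}
Moreover, $\AM(A_p(G))=\frac12(1+2^{s(p)})$ if and only if $[G:Z(G)]=4$.
\end{theorem}

\begin{proof}
If $G$ is abelian, then $\AM(A_p(G))=1$ by Theorem \ref{exact}(ii). Otherwise, Theorem \ref{lower} and Proposition \ref{Jprop}(ii) give $\AM(A_p(G))\geq\frac12(1+2^s)$, and equality forces $[G:Z(G)]=4$.

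Conversely, let $[G:Z(G)]=4$. Then $G$ has an open, abelian subgroup $H$ of index two. Each irreducible representation of $G$ is a character or has degree two; in the latter case, it is induced from a character of $H$ by Frobenius reciprocity. Hence, $G$ is monomial, and Theorem \ref{exact}(ii) and Proposition \ref{Jprop}(ii) apply.
\end{proof}

\begin{remarks}
\item For $p=2$, the equivalence in Theorem \ref{gap} and the ``only if'' part of its last assertion are due to Choi (\cite{Cho}). The ``if'' part for $p=2$ and discrete $G$ is in \cite{CG}.
\item Since $\AD$ is multiplicative (\cite[Proposition 2.9]{Cho}), Theorem \ref{exact}(i) shows that $\AM(A(G\times H))=\AM(A(G))\AM(A(H))$ for all locally compact groups $G$ and $H$. This answers \cite[Question 1.1]{CG}.
\item The dihedral group of order eight has an irreducible representation of degree two, and its center has index four. As $s^{-1}\log_2\frac{1+2^s}{2}\to\frac12$ for $s\to0$, the exponent $\max\{p,p'\}$ in Theorem \ref{main} cannot be replaced by $c\max\{p,p'\}$ with an absolute constant $c<1$.
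\end{remarks}

One might expect from Theorem \ref{exact} that (\ref{basic}) is always an equality. This is not the case:

\begin{theorem}\label{finite}
For a finite group $G$ and $p\in(1,\infty)\setminus\{2\}$, the following are equivalent:
\begin{items}
\item $G$ is monomial;
\item $\AM(A_p(G))=|G|^{-1}\sum_{\pi\in\hat G}d_\pi^{2+s(p)}$.
\end{items}
\end{theorem}

\begin{proof}
(i) $\Longrightarrow$ (ii) is contained in Theorem \ref{exact}(ii).

(ii) $\Longrightarrow$ (i): Note that $0<s<1$. Normalize Haar measure to have mass one. Every approximate diagonal converges to the indicator function $\chi_D$ of the diagonal $D$ of $G\times G$, so that $\AM(A_p(G))=\|\chi_D\|$. By compactness, we can therefore write
\[
  \chi_D=\sum_jc_jf^j\otimes g^j\qquad\text{with}\quad c_j>0\quad\text{and}\quad\sum_jc_j=J_s(G),
\]
where the sum is finite and all $f^j$ and $g^j$ are elementary. For $\pi\in\hat G$, let $E_\pi$ be the span of the coefficient functions of $\pi$, and let $P_\pi$ be the orthogonal projection of $L^2(G)$ onto $E_\pi$. The $f^j$ span $L^2(G)$. It is thus enough to show that each $f^j$ lies in $E_\pi$ for some $\pi$ that is induced from a character.

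Define bilinear forms
\[
  T_z(f,g):=\sum_\pi d_\pi^z\int_G(P_\pi f)\,g=\sum_\pi d_\pi^z\int_G(P_\pi f)(P_{\bar\pi}g)\qquad(z\in\comps).
\]
Recall that $\|f\|_{A(G)}=\sum_\pi\|P_\pi f\|_{A(G)}$ and that $d_\pi^{1/2}\|P_\pi f\|_2\leq\|P_\pi f\|_{A(G)}$. We have
\begin{align}
  |T_z(f,g)|&\leq\|f\|_2\|g\|_2&&(\re z=0),\label{left}\\
  |T_z(f,g)|&\leq\sum_\pi d_\pi\|P_\pi f\|_2\|P_{\bar\pi}g\|_2\leq\sum_\pi\|P_\pi f\|_{A(G)}\|P_{\bar\pi}g\|_{A(G)}&&(\re z=1).\label{right}
\end{align}
By (\ref{thorin}) and the three lines theorem, the entire functions $\Phi_j(z):=T_z(f^j_z,g^j_z)$ are bounded by $1$ on the strip $0\leq\re z\leq1$. On the other hand,
\[
  \sum_jc_j\Phi_j(s)=\sum_{x\in G}T_s(\delta_x,\delta_x)=\frac1{|G|}\sum_\pi d_\pi^s\Tr P_\pi=J_s(G)=\sum_jc_j.
\]
Hence, $\Phi_j(s)=1$ for each $j$, and $\Phi_j\equiv1$ by the maximum principle.

Fix $j$, and write $f:=f^j=\xi\ast\check\eta$. Since $\Phi_j(1)=1$, it follows from (\ref{thorin}) and (\ref{right}) that there is $\pi\in\hat G$ with $f_1\in E_\pi$ and $\|f_1\|_2=d^{-1/2}$, where $d:=d_\pi$.

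For $\re z=0$, it follows from (\ref{thorin}) and (\ref{left}) that $|f_z|\equiv1$. In the formula $f_z(x)=\int_G\xi_z(xw)\eta_z(w)\,dw$, the integrand is then dominated by the probability density $|\eta(w)|^{p'}$. We conclude that
\[
  \xi_z(xw)\eta_z(w)=|\eta(w)|^{p'}f_z(x)\qquad(x,w\in G),
\]
first for $\re z=0$ and then, by analyticity, for all $z\in\comps$. Let $S:=\supp\eta$. Setting $z=1$ and taking $L^2$-norms in $x$, we see that $|\eta|^{p'}=d$ on $S$. Thus $|S|=|G|/d$, and
\[
  f_z(x)=d^{-z/2}\sgn(\eta(w))\,\xi_z(xw)\qquad(x\in G,\ w\in S,\ z\in\comps).
\]
Consequently,
\[
  f_z(xvw^{-1})=\frac{\sgn(\eta(w))}{\sgn(\eta(v))}\,f_z(x)\qquad(x\in G,\ v,w\in S,\ z\in\comps).
\]

Let $H$ be the subgroup generated by $SS^{-1}$, so that $[G:H]\leq d$. Since $f_1\neq0$, there is a character $\gamma$ of $H$ such that all the functions $f_z$ belong to
\[
  E:=\{g\in L^2(G):g(xh)=\gamma(h)g(x)\text{ for }x\in G,\ h\in H\}.
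\]
This space is invariant under left translation, carries the representation $\Ind_H^G\bar\gamma$, and has dimension at most $d$. The left translates of $f_1$ span a subspace of $E\cap E_\pi$ of dimension at least $d$. Hence, $E\subset E_\pi$ and $\bar\pi\cong\Ind_H^G\bar\gamma$. Therefore $\pi$ is induced from a character, and $f=f_s\in E_\pi$.
\end{proof}

\begin{remark}
For instance, (\ref{basic}) is strict for $\mathrm{SL}_2(\mathbb F_3)$ and for the alternating group on five letters whenever $p\neq2$. For almost abelian groups that are not monomial, we have $J_{s(p)}(G)\leq\AM(A_p(G))\leq J_1(G)$, but we do not know the exact value unless $p=2$.
\end{remark}

\section{The Cohen--Host theorem fails on $L^p$-spaces}

By the Cohen--Host theorem (\cite{Hos}), the idempotents of $B(G)$ are the indicator functions of the sets in the coset ring ${\cal R}(G)$, the ring of sets generated by the cosets of open subgroups. In the remarks following the proof of \cite[Theorem 2.2]{Run2}, Runde raised the possibility of extending this to coefficient functions of isometric representations on $L^p$-spaces. Such an extension would imply that the hull of a closed ideal of $A_p(G)$ with a bounded approximate identity lies in ${\cal R}(G_d)$.

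Both statements are false, already for $G=\ints$. The proof is a variant of the classical Riesz product construction, and the phenomenon may be familiar to specialists in $L^p$-multipliers.

\begin{proposition}
Let $p\in(1,\infty)\setminus\{2\}$, and let $L:=\{2^k:k\in\posints\}$. Then $L\notin{\cal R}(\ints)$, but:
\begin{items}
\item $\chi_L$ is a coefficient function of an isometric representation of $\ints$ on an $L^p$-space;
\item the ideal $\{f\in A_p(\ints):\supp f\subset L\}$ has a bounded approximate identity.
\end{items}
\end{proposition}

\begin{proof}
Each set in ${\cal R}(\ints)$ differs from a periodic set by a finite set, so that $L\notin{\cal R}(\ints)$.

Set $a:=\frac13\,2^{1/p}$ and $b:=\frac13\,2^{1/p'}$, and note that $a\neq b$. For $c\in L$ and $|\zeta|=1$, we have
\begin{align*}
  \tfrac13\,(\delta_0+2^{1/p}\zeta\delta_c)\ast(\delta_0+2^{1/p'}\bar\zeta\delta_c)^\vee&=\delta_0+a\zeta\delta_c+b\bar\zeta\delta_{-c},\\
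  \tfrac13\,(2^{1/p}\delta_0-\zeta\delta_c)\ast(2^{1/p'}\delta_0-\bar\zeta\delta_c)^\vee&=\delta_0-b\zeta\delta_c-a\bar\zeta\delta_{-c}.
\end{align*}
Both functions are of the form $\xi\ast\check\eta$ with unit vectors $\xi\in\ell^p(\ints)$ and $\eta\in\ell^{p'}(\ints)$ supported on $\{0,c\}$. Their convex combination with the weights $\frac a{a+b}$ and $\frac b{a+b}$ is $\delta_0+(a-b)\zeta\delta_c$.

Let $F\subset L$ be finite. Distinct subsets of $F$ have distinct sums. Hence, a convolution product of unit vectors supported on the sets $\{0,c\}$, one for each $c\in F$, is again a unit vector. By multilinearity, the convolution product $R_\zeta$ of the functions $\delta_0+(a-b)\zeta\delta_c$ with $c\in F$ lies in the unit ball of $A_p(\ints)$. The mean of $\bar\zeta R_\zeta$ over the unit circle is $(a-b)\chi_F$, so that
\[
  \|\chi_F\|_{A_p(\ints)}\leq\frac1{|a-b|}.
\]

By \cite[Proposition 2.3]{Run2}, a pointwise limit of a bounded net in $A_p(\ints)$ is a coefficient function of an isometric representation on an $L^{p'}$-space. Interchanging $p$ and $p'$, we obtain (i).

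The finitely supported functions are dense in $A_p(\ints)$, and the net $(\chi_F)_F$ is bounded. Therefore $(\chi_Ff)_F$ converges in norm for each $f\in A_p(\ints)$, necessarily to $\chi_Lf$. This proves (ii).
\end{proof}

\end{document}
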